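\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill$\Box$\medskip}

\newcommand\RR{\mathbb{R}}
\newcommand\BB{\mathbb{B}}
\newcommand\Alg{\textsc{Alg}}
\newcommand\Opt{\textsc{Opt}}
\newcommand\cost{\operatorname{cost}}
\newcommand\conv{\operatorname{conv}}
\newcommand\Yy{\mathcal{Y}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title{The competitive ratio of chasing quasiconvex functions is exponential in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In function chasing, a server moves in $\RR^d$ while cost functions arrive one at a time. The server pays for its movement and for the value of each function at the point where it serves it. Convex functions can be chased with competitive ratio $d+1$, and arbitrary functions cannot be chased at all. We consider quasiconvex functions, that is, functions with convex sublevel sets. A basic example is convex body chasing in which each body may be skipped for a penalty. To our knowledge, no finite ratio was known for this problem, even in the plane.

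We show that the deterministic competitive ratio is $2^{\Theta(d)}$ in every $d$-dimensional normed space. The upper bound also holds for sums of quasiconvex functions, and the lower bound of $2^d$ holds already for polytopes with penalties. The algorithm is built on the potential of a pair of extreme offline solutions that Sitters used for the generalized 2-server problem. We conclude with some open problems.
\end{abstract}

\section{Introduction}

The work function of an online problem records, for every state, the cheapest way to serve the past requests and end in that state. Many analyses depend on a special property of this function, such as convexity. Sitters' analysis of the generalized 2-server problem~\cite{Sitters} is an exception. It follows a few extreme offline solutions and uses only the geometry of a single request. We apply this idea to a chasing problem whose work function is not convex.

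In \emph{function chasing} a server starts at a point $x_0=\mathcal{O}$ of a $d$-dimensional normed space. At time $t=1,2,\dots$ it receives a request $f_t:\RR^d\to[0,\infty]$, moves to a point $x_t$, and pays
\[\|x_t-x_{t-1}\|+f_t(x_t).\]
Requests are lower semicontinuous and not identically infinite. An algorithm is \emph{$C$-competitive} if its cost satisfies $\Alg\leqslant C\cdot\Opt+C'$ on all request sequences, where $\Opt$ is the optimal offline cost and $C'$ is a constant. It is \emph{strictly} $C$-competitive if we may take $C'=0$. All algorithms in this paper are deterministic.

Friedman and Linial~\cite{FL} asked how the geometry of the requests determines whether they can be chased, and they conjectured that convex sets can be chased in every dimension. The conjecture is now a theorem, and so is its extension to convex functions. Convexity of a function is a condition on its values as well as on its geometry. The purely geometric condition is that all sublevel sets $\{x: f(x)\leqslant\theta\}$ are convex, and such a function is called \emph{quasiconvex}. Is this condition enough? We know of no earlier answer for any $d\geqslant2$.

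We prove that it is enough and determine the price. There is a strictly $2^{O(d)}$-competitive algorithm (Theorem~\ref{th:upper}), and no algorithm has a ratio below $2^d$ (Theorem~\ref{th:lower}). Thus quasiconvex functions can be chased, but they are exponentially harder to chase than convex ones. The base of the exponential in our upper bound is large, and we make no claim about running time.

\subsection{Known competitive ratios}

Function chasing is a metrical task system. With unrestricted costs the ratio on $n$ points is $2n-1$~\cite{BLS}, so no finite ratio is possible in $\RR^d$.

Friedman and Linial~\cite{FL} gave a competitive algorithm for convex sets in the plane. Affine subspaces were treated in~\cite{ABNPSS}, nested convex sets in~\cite{BBEKU,ABCGL}, and convex functions on the line in~\cite{BGKPSS}. Bubeck, Lee, Li and Sellke~\cite{BLLS} proved the conjecture with ratio $2^{O(d)}$. Argue, Gupta, Tang and Guruganesh~\cite{AGTG} and Sellke~\cite{Sellke} reduced the ratio to $O(d)$. Sellke's bound is $d+1$ for convex functions in any norm. Christianson~\cite{Christianson} recently gave a linear lower bound in every norm.

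The linear upper bounds place the server at an average of good offline positions. By Jensen's inequality, this average pays at most the average service cost. With a quasiconvex function it may pay as much as the worst position that has positive weight. Theorem~\ref{th:lower} shows that this loss cannot be repaired within a polynomial factor.

The results we know for nonconvex costs need other assumptions. Lin, Goel and Wierman~\cite{LGW} use predictions and a growth condition around the minimizer. Bansal and Coester~\cite{BC} allow nonconvex monotone costs that depend on one coordinate of an allocation. On the negative side, two servers cannot chase convex functions in the plane~\cite{BRS}.

\subsection{Special cases and variants}

For a closed convex set $K$ and a number $\pi>0$, the \emph{penalty request} $(K,\pi)$ is the function that is $0$ on $K$ and $\pi$ elsewhere. It is quasiconvex. So is every nondecreasing function of the distance to $K$, for example a truncated or concave one.

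Sums of such functions are usually not quasiconvex. An example is the total penalty of a batch of convex constraints. Our algorithm handles these sums too, because it needs only the following property, which defines the $P$-functions of~\cite{DPP}.

\begin{definition}
A request $f$ is \emph{admissible} if $f(z)\leqslant f(x)+f(y)$ whenever $z$ lies on the segment from $x$ to $y$.
\end{definition}

Quasiconvex requests are admissible, and the defining inequality is preserved by sums and by restriction to a flat (an affine subspace). By induction on $n$, an admissible $f$ satisfies
\begin{equation}\label{eq:hull}
f(z)\leqslant f(y_1)+\dots+f(y_n)\qquad\text{for all }z\in\conv\{y_1,\dots,y_n\}.
\end{equation}

Another variant has requests that are finite only on a flat of dimension $n$, which may change with time. For convex requests in Euclidean space, a ratio that depends only on $n$ is given in~\cite{AGG}. We obtain $2^{O(n)}$ for all admissible requests (Theorem~\ref{th:flat}).

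\subsection{The pair potential}

Let $W$ be the work function and let $0<\lambda<1$. Up to a factor 2, the first part of the potential in~\cite{Sitters} is
\begin{equation}\label{eq:sitters}
\min_{a,b}\ \bigl[W(a)+W(b)-\lambda\|a-b\|\bigr].
\end{equation}
It selects two offline solutions that are cheap and far apart. Sitters adds a term for the slack of a third solution with respect to a hull of these two. The hull is chosen so that, in the critical case, it lies in the request whenever the two solutions do. A second potential covers the case in which the first does not increase enough, and this case has lower dimension. He proposes a sum of potentials, one for each dimension, as a route to larger problems.

We follow this plan. Inequality~\eqref{eq:hull} says that the hull of a few cheap solutions is cheap. Our $j$-th potential is~\eqref{eq:sitters} with the distance measured modulo the best subspace of dimension $j$. Unlike~\cite{Sitters}, we do not analyze the work function algorithm. The potentials are used to steer a recursive algorithm.

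Some other ingredients also have a history. Recursion on affine slices, and the separation of wide from narrow directions, appear in~\cite{BBEKU,ABCGL,BLLS}. Maximizing over subspaces is modeled on Kolmogorov widths. Lemma~\ref{lem:count} is the perceptron argument~\cite{Novikoff} with a moving comparator, as in~\cite{Zinkevich}. The lower bound adapts the two-branch recursion for layered graph traversal of Fiat et al.~\cite{FFKRRV}.

\subsection{Paper outline and proof sketch}

Section~\ref{sec:prelim} contains three general lemmas. Section~\ref{sec:upper} proves the upper bound, and Section~\ref{sec:flat} adjusts it to requests of low dimension. Section~\ref{sec:lower} gives the lower bound, and Section~\ref{sec:notes} lists open problems. With each lemma we indicate where it is used.

The algorithm divides time into \emph{epochs}, epochs into \emph{stages}, and stages into \emph{phases}.

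An epoch fixes a scale $R$, which is read off from~\eqref{eq:sitters}. It ends when this potential and the optimal cost together have increased by a constant fraction of $R$. Until then, some ball of radius $R$ contains two cheap solutions that are far apart. It remains to serve an epoch at cost $2^{O(d)}R$.

A stage fixes a subspace $E$. The two solutions force a gap between the potentials of dimensions $0$ and $d$. So for some $k$ there is a gap of order $R/k^2$ between the potentials of dimensions $k-1$ and $k$. Let $E$ be the best subspace of dimension $k$. As long as half of the gap remains, the cheap solutions are spread out in \emph{every} direction of $E$.

A phase fixes a point $c\in E$ and runs the algorithm for dimension $d-k$ in the slice $c+E^\perp$. It lasts while cheap solutions surround the slice. Their hull then contains a cheap solution that stays in the slice. When they no longer surround it, we move $c$.

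The main point is that an epoch has only $A^k$ phases of codimension $k$, where $A$ does not depend on $d$. This gives the recurrence $C_d=O(\sum_{k\geqslant1}A^kC_{d-k})$ for the ratio, and hence $C_d=2^{O(d)}$.

\section{Preliminaries}\label{sec:prelim}

From now on $|\cdot|$ is the Euclidean norm, and distances are Euclidean unless stated otherwise. All requests are admissible, and
\[\lambda=1/5.\]
A \emph{path} on the time interval $[s,t]$ is a sequence of points $y=(y_s,\dots,y_t)$, and
\[\cost(y)=\sum_{\tau=s+1}^{t}\bigl(|y_\tau-y_{\tau-1}|+f_\tau(y_\tau)\bigr).\]
The two parts of this sum are the \emph{length} and the \emph{service cost} of $y$. The first point $y_s$ is free and serves no request. By~\eqref{eq:hull}, a fixed convex combination of paths costs at most the sum of their costs.

\subsection{Work functions and pairs}

A \emph{work function} on a closed convex domain $D$ starts from a 1-Lipschitz function and evolves by
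\begin{equation}\label{eq:step}
U_t(x)=\min_{y\in D}\ \bigl[U_{t-1}(y)+f_t(y)+|y-x|\bigr].
\end{equation}
We use two of them. One has domain $\RR^d$ and starts from $|x-\mathcal{O}|$. The other has a ball as its domain and starts from $0$. In both cases the minima over points and paths below are attained, by lower semicontinuity and because the functions have bounded sublevel sets. Each $U_t$ is 1-Lipschitz, and $U_t\geqslant U_{t-1}$. For $s\leqslant t$,
\begin{equation}\label{eq:dp}
U_t(x)=\min\ \bigl\{U_s(y_s)+\cost(y)+|y_t-x|\ :\ y\text{ is a path in $D$ on }[s,t]\bigr\}.
\end{equation}
For a linear subspace $E$, let $|z|_E$ be the distance from $z$ to $E$, and put
\[H^E(U)=\min_{a,b\in D}\ \bigl[U(a)+U(b)-\lambda|a-b|_E\bigr].\]
Then $H^E(U_t)$ is nondecreasing in $t$. Taking $a=b$ shows that it is at most $2\min U_t$, with equality for $E=\RR^d$.

\begin{lemma}\label{lem:pair}
For $s\leqslant t$ there are paths $a,b$ in $D$ on $[s,t]$ with
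\[U_s(a_s)+U_s(b_s)-\lambda|a_s-b_s|_E+(1-\lambda)\bigl(\cost(a)+\cost(b)\bigr)\leqslant H^E(U_t).\]
(Used in Lemmas~\ref{lem:two} and~\ref{lem:spread}.)
\end{lemma}
\begin{proof}
Let $x,x'$ attain $H^E(U_t)$, and let $a,b$ attain~\eqref{eq:dp} for $x$ and $x'$. Put $Q=\cost(a)+\cost(b)+|a_t-x|+|b_t-x'|$. Then $U_t(x)+U_t(x')=U_s(a_s)+U_s(b_s)+Q$, and $|x-x'|_E\leqslant|a_s-b_s|_E+Q$. Subtract $\lambda$ times the second relation from the first.
\end{proof}

\subsection{Surrounding a slice}

In this subsection $E$ is a subspace of dimension $k\geqslant1$, $P$ is the orthogonal projection onto $E$, and $N=10^k$. We use the following consequence of the separation theorem. If $S\subseteq E$ and every unit vector $u\in E$ has $\ip{u}{z}\geqslant\rho$ for some $z\in S$, then the closure of $\conv S$ contains the ball of radius $\rho$ in $E$. So $\conv S$ contains the open ball.

\begin{lemma}\label{lem:finite}
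Let $S\subseteq E$ and $\rho>0$. Suppose that every unit vector $u\in E$ has $\ip{u}{z}\geqslant\rho$ for some $z\in S$. Then a subset of at most $N$ points of $S$ has the same property with $\rho/2$. (Used in Lemmas~\ref{lem:slice} and~\ref{lem:spread}.)
\end{lemma}
\begin{proof}
The unit sphere of $E$ has a $\frac12$-net of at most $5^k$ points, by the usual volume comparison. For each net point $v$, the point $\frac34\rho v$ lies in $\conv S$. By Carath\'eodory's theorem it is a convex combination of at most $k+1$ points of $S$. Keep these points, at most $(k+1)5^k\leqslant N$ in total. Every unit vector $u$ has a net point $v$ with $\ip{u}{v}\geqslant\frac78$. One of the points kept for $v$ therefore has $\ip{u}{z}\geqslant\frac{21}{32}\rho>\rho/2$.
\end{proof}

Let $\BB$ be the closed ball of radius $R$ around $0$. Let $0<r\leqslant R$ and $\delta=r/(4N)$.

\begin{definition}\label{def:surround}
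A point $c\in E$ is \emph{surrounded} on $[s,t]$ if for every unit vector $u\in E$ there is a path $y$ in $\BB$ on $[s,t]$ with
\[\cost(y)\leqslant\delta\quad\text{and}\quad\ip{u}{y_s-c}\geqslant r.\]
A unit vector $u\in E$ for which there is no such path is a \emph{witness}.
\end{definition}

\begin{lemma}\label{lem:slice}
If $c$ is surrounded on $[s,t]$, then there is a path on $[s,t]$ of cost at most $3R$ that stays in $\BB\cap(c+E^\perp)$. (Follows from Lemma~\ref{lem:finite}. Used in Lemma~\ref{lem:phase}.)
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:finite} to the points $Py_s-c$ of the paths in Definition~\ref{def:surround}. This gives a set $Y$ of at most $N$ paths whose total cost is at most $N\delta=r/4$. Each path has length at most $\delta\leqslant r/4$. So at every time $\tau\in[s,t]$,
\begin{equation}\label{eq:ball}
\conv\{Py_\tau:y\in Y\}\text{ contains the ball of radius $r/4$ around $c$ in $E$.}
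\end{equation}
We construct points $x_\tau\in\conv\{y_\tau:y\in Y\}$ with $Px_\tau=c$. The point $x_s$ exists by~\eqref{eq:ball}.

Suppose that $x_{\tau-1}=\sum_y w_y\,y_{\tau-1}$ is given as a convex combination. Put $x'=\sum_y w_y\,y_\tau$ and $e_\tau=\sum_y|y_\tau-y_{\tau-1}|$. Then $|x'-x_{\tau-1}|\leqslant e_\tau$, and so $|Px'-c|\leqslant e_\tau$. If $Px'=c$, take $x_\tau=x'$. Otherwise~\eqref{eq:ball} gives a point $x''\in\conv\{y_\tau:y\in Y\}$ with
\[Px''=c-\frac r4\cdot\frac{Px'-c}{|Px'-c|}.\]
Let $x_\tau$ be the point between $x'$ and $x''$ that projects to $c$. Its weight on $x''$ is at most $4e_\tau/r$, and $|x'-x''|\leqslant2R$. Hence $|x_\tau-x_{\tau-1}|\leqslant(1+8R/r)e_\tau$.

By~\eqref{eq:hull} we also have $f_\tau(x_\tau)\leqslant\sum_yf_\tau(y_\tau)$. The cost of $x$ is therefore at most $(1+8R/r)\cdot r/4\leqslant3R$.
\end{proof}

\section{The upper bound}\label{sec:upper}

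\begin{theorem}\label{th:upper}
There is an absolute constant $B$ such that admissible requests, and in particular quasiconvex requests, can be chased with strict competitive ratio $B^d$ in Euclidean $\RR^d$. In any $d$-dimensional normed space they can be chased with strict ratio $\sqrt d\,B^d$.
\end{theorem}

The second statement follows from the first. By John's theorem, every $d$-dimensional normed space has a Euclidean norm with $|x|\leqslant\|x\|\leqslant\sqrt d\,|x|$, and we run the algorithm for that norm.

We prove the first statement by induction on $d$. In dimension $0$ the ratio is $C_0=1$. Let $d\geqslant1$, and assume that for each $j<d$ we have a strictly $C_j$-competitive algorithm $\Alg_j$ for dimension $j$, with $C_j\geqslant1$.

\subsection{The potential function}

Let $W_t$ be the work function on $\RR^d$ with $W_0(x)=|x-\mathcal{O}|$. Define
\[m_t=\min W_t,\qquad H_t=H^{\{0\}}(W_t),\qquad \Pi_t=m_t+H_t.\]
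Here $m_t$ is the optimal cost of the first $t$ requests, and $H_t$ is the pair potential~\eqref{eq:sitters}. Both are nondecreasing and start at $0$, and $H_t\leqslant2m_t$. So $0\leqslant\Pi_t\leqslant3\,\Opt$.

Each epoch begins at a time $s$ at which the server is at a minimizer $p$ of $W_s$. The first epoch begins at time $0$. We set
\[\sigma=2m_s-H_s,\qquad R=8\sigma,\]
and let $\BB$ be the closed ball of radius $R$ around $p$. Note that $0\leqslant\sigma\leqslant2\,\Opt$. Using the pair $(x,p)$ in the definition of $H_s$ gives
\begin{equation}\label{eq:near}
\lambda|x-p|\leqslant\sigma+W_s(x)-m_s\qquad\text{for all }x.
\end{equation}
A time $t\geqslant s$ is \emph{regular} for this epoch if $\Pi_t-\Pi_s<\sigma/100$. The first request after $s$ whose time is not regular \emph{closes} the epoch. If $\sigma=0$, this is request $s+1$.

\begin{lemma}\label{lem:close}
Suppose that request $t$ closes the epoch, and let $p'$ minimize $W_t$. Then
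\[|p'-p|+f_t(p')\leqslant506\,(\Pi_t-\Pi_s).\]
(Used in the proof of Theorem~\ref{th:upper}.)
\end{lemma}
\begin{proof}
Let $y$ attain~\eqref{eq:step} for $x=p'$. Then $W_t(y)\leqslant W_t(p')-|y-p'|$, so $y=p'$. Hence $f_t(p')=m_t-W_{t-1}(p')\leqslant m_t-m_s$. Since $W_s(p')\leqslant m_t$, inequality~\eqref{eq:near} gives $|p'-p|\leqslant5(\sigma+m_t-m_s)$. Finally, $m_t-m_s\leqslant\Pi_t-\Pi_s$ and $\sigma\leqslant100(\Pi_t-\Pi_s)$.
\end{proof}

\begin{lemma}\label{lem:two}
If $t$ is regular, then there are two paths $o,y$ in $\BB$ on $[s,t]$ with
\[\cost(o)+\cost(y)\leqslant R/100\quad\text{and}\quad|o_t-y_t|\geqslant R/5.\]
(Follows from Lemma~\ref{lem:pair}. Used in Lemma~\ref{lem:gap} and in the definition of the algorithm.)
\end{lemma}
\begin{proof}
Both $m_t-m_s$ and $H_t-H_s$ are less than $\sigma/100$. Let $o$ attain~\eqref{eq:dp} for a minimizer of $W_t$. Then $W_s(o_s)+\cost(o)\leqslant m_t$. Hence $\cost(o)\leqslant\sigma/100$, and $|o_s-p|\leqslant5.05\sigma$ by~\eqref{eq:near}.

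Take $a,b$ from Lemma~\ref{lem:pair} with $E=\{0\}$. The quantity $W_s(a_s)+W_s(b_s)-\lambda|a_s-b_s|$ is at least $H_s$, so $\cost(a)+\cost(b)\leqslant\sigma/80$. It is also at least $2m_s-\lambda|a_s-b_s|$, so
\[|a_s-b_s|\geqslant5(2m_s-H_t)>4\sigma.\]
Thus one of the two paths, say $a$, has $|a_s-o_s|\geqslant2\sigma$.

Put $y=(1-\theta)o+\theta a$ with $\theta=2\sigma/|a_s-o_s|$. Then $|y_s-o_s|=2\sigma$, and
\[\cost(o)+\cost(y)\leqslant2\cost(o)+\cost(a)<0.04\sigma.\]
So both paths stay within $7.1\sigma$ of $p$, and $|o_t-y_t|\geqslant1.96\sigma$. The claims follow from $R=8\sigma$.
\end{proof}

\subsection{One potential for each dimension}

Fix an epoch with $\sigma>0$, and take $p$ as the origin of the coordinates. Let $V_t$ be the work function on $\BB$ that starts from $V_s=0$. By Lemma~\ref{lem:two}, it is finite at regular times. For $j=0,1,\dots,d$ define
\[\Phi_j(t)=\max_{\dim E=j}H^E(V_t).\]
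The maximum exists because $H^E(V_t)$ is continuous in $E$. Each $\Phi_j$ is nondecreasing in $t$. For $k=1,\dots,d$ we use the parameters
\[\gamma_k=\frac{R}{40k(k+1)},\qquad N_k=10^k,\qquad r_k=\frac{\gamma_k}{12N_k},\qquad\delta_k=\frac{r_k}{4N_k}.\]

\begin{lemma}\label{lem:gap}
At every regular time $t$, all $\Phi_j(t)$ lie in $[-2R/5,\ R/100]$, and there is a $k\in\{1,\dots,d\}$ with
\[\Phi_k(t)-\Phi_{k-1}(t)\geqslant\gamma_k.\]
(Follows from Lemma~\ref{lem:two}. Used in the definition of the algorithm and in Lemma~\ref{lem:epoch}.)
\end{lemma}
\begin{proof}
The lower bound holds because $V_t\geqslant0$ and $\BB$ has diameter $2R$. The paths of Lemma~\ref{lem:two} give $V_t(o_t)+V_t(y_t)\leqslant R/100$. Hence $\Phi_j(t)\leqslant2\min V_t\leqslant R/100$. They also give
\[\Phi_0(t)\leqslant R/100-\lambda R/5<-R/40.\]
On the other hand, $\Phi_d(t)=2\min V_t\geqslant0$. The $d$ differences thus add up to more than $R/40$, while $\sum_k\gamma_k<R/40$.
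\end{proof}

\subsection{The algorithm}

A new epoch with $\sigma>0$ begins a new stage, and a new stage begins a new phase.

When a stage begins, say at time $s'$, we choose an \emph{index} $k$ as in Lemma~\ref{lem:gap} and a subspace $E$ of dimension $k$ with $H^E(V_{s'})=\Phi_k(s')$. We set the \emph{center} to $c=0$. Definition~\ref{def:surround} is used with this $E$ and with $N_k$, $r_k$ and $\delta_k$.

When a phase begins, say at time $s''$, we start a fresh copy of $\Alg_{d-k}$ at the point $c$ of the flat $F=c+E^\perp$.

A \emph{default point} for request $t$ is a point $x\in\BB$ with $f_t(x)\leqslant R$. By Lemma~\ref{lem:two}, one exists if $t$ is regular. Request $t$ is served by the first of the following rules that applies.

\begin{enumerate}
\item If $t$ is not regular, move to a minimizer of $W_t$. A new epoch begins at time $t$.
\item If $\Phi_{k-1}(t)>\Phi_{k-1}(s')+\gamma_k/2$, move to a default point. A new stage begins at time $t$.
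\item If $c$ is not surrounded on $[s'',t]$, move to a default point. Choose a witness $u$, and replace $c$ by the point of $\BB\cap E$ nearest to $c-r_ku$. A new phase begins at time $t$.
\item Otherwise, give the restriction of $f_t$ to $F$ to the current copy of $\Alg_{d-k}$, and move to the point that it chooses.
\end{enumerate}
In Rule~4 the restriction is not identically infinite, by Lemma~\ref{lem:slice}. So the algorithm $\Alg_d$ is well defined.

\subsection{The potential applied to the algorithm}

To bound the movement, we let the server return to $p$ at the end of every phase. By the triangle inequality, these detours can only increase the cost. A request served by Rule~2 or~3 is charged to the phase that it ends. A request served by Rule~1 is then served from $p$, and Lemma~\ref{lem:close} bounds its cost.

\begin{lemma}\label{lem:phase}
A phase in a stage of index $k$ costs at most $13R\,C_{d-k}$. (Follows from Lemma~\ref{lem:slice}. Used in Lemma~\ref{lem:epoch}.)
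\end{lemma}
\begin{proof}
Suppose that Rule~4 is used in the phase, and let $t$ be the last time at which it is used. Then $c$ is surrounded on $[s'',t]$. Lemma~\ref{lem:slice} gives a path in $\BB\cap F$ of cost at most $3R$. Its first point projects to $c$, so it is within distance $R$ of $c$. The instance given to $\Alg_{d-k}$ therefore has optimal cost at most $4R$, and $\Alg_{d-k}$ pays at most $4RC_{d-k}$. Returning to $c$ costs at most the same amount.

The trip from $p$ to $c$ and back costs at most $2R$. A trip from $p$ to a default point and back, including the service, costs at most $3R$.
\end{proof}

For the next two lemmas, fix a stage that begins at time $s'$, and omit its index $k$ from $\gamma,N,r,\delta$. Let $t$ be the last time at which Rule~3 or~4 is used in the stage, or $t=s'$ if there is none. Then
\begin{equation}\label{eq:stage}
\Phi_{k-1}(t)\leqslant\Phi_{k-1}(s')+\gamma/2\leqslant H^E(V_{s'})-\gamma/2.
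\end{equation}
The next lemma turns this gap into a family of solutions that is spread out during the whole stage. The family is chosen in hindsight and is used only in the analysis.

\begin{lemma}\label{lem:spread}
There is a list $\Yy$ of at most $2N$ paths in $\BB$ on $[s',t]$, of average cost at most $R/4$, with the following property. Let $z_\tau$ be the average of the points $Py_\tau$ for $y\in\Yy$. Then for every $\tau\in[s',t]$ and every unit vector $v\in E$, some $y\in\Yy$ has
\[\ip{v}{y_\tau-z_\tau}\geqslant3r.\]
(Follows from Lemmas~\ref{lem:pair} and~\ref{lem:finite}. Used in Lemma~\ref{lem:count}.)
\end{lemma}
\begin{proof}
Let $u\in E$ be a unit vector, and let $E'=E\cap u^\perp$. This subspace has dimension $k-1$, and $|x|_{E'}\leqslant|x|_E+|\ip{u}{x}|$ for all $x$. Apply Lemma~\ref{lem:pair} to $V$ and $E'$ on $[s',t]$, and call the paths $a^u$ and $b^u$. Put
\[D_u=\ip{u}{a^u_{s'}-b^u_{s'}},\qquad Q_u=\cost(a^u)+\cost(b^u).\]
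After exchanging the two paths if necessary, $D_u\geqslant0$. By the definition of $H^E$,
\[V_{s'}(a^u_{s'})+V_{s'}(b^u_{s'})-\lambda|a^u_{s'}-b^u_{s'}|_{E'}\geqslant H^E(V_{s'})-\lambda D_u.\]
Lemma~\ref{lem:pair} and~\eqref{eq:stage} now give
\[H^E(V_{s'})-\lambda D_u+(1-\lambda)Q_u\leqslant H^{E'}(V_t)\leqslant\Phi_{k-1}(t)\leqslant H^E(V_{s'})-\gamma/2.\]
Since $\lambda=1/5$, this says that
\begin{equation}\label{eq:margin}
D_u\geqslant4Q_u+\tfrac52\gamma.
\end{equation}
In particular $D_u>0$. Also $Q_u\leqslant R/2$, because $D_u\leqslant2R$.

The point $P(a^u_{s'}-b^u_{s'})/D_u$ has inner product $1$ with $u$. Apply Lemma~\ref{lem:finite} to these points with $\rho=1$. We obtain a set $I$ of at most $N$ directions such that every unit vector $v\in E$ has $\ip{v}{a^u_{s'}-b^u_{s'}}\geqslant D_u/2$ for some $u\in I$. For this $u$ and all $\tau\in[s',t]$, inequality~\eqref{eq:margin} gives
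\[\ip{v}{a^u_\tau-b^u_\tau}\geqslant D_u/2-Q_u\geqslant D_u/4\geqslant\gamma/2.\]

Let $\Yy$ consist of $a^u$ and $b^u$ for $u\in I$. Its average cost is at most $R/4$. The numbers $\ip{v}{y_\tau-z_\tau}$, for $y\in\Yy$, add up to zero, and two of them differ by at least $\gamma/2$. So the largest is at least $\gamma/(2|\Yy|)\geqslant\gamma/(4N)=3r$.
\end{proof}

\begin{lemma}\label{lem:count}
The stage has at most $7N^2(R/r)^2$ phases. (Follows from Lemma~\ref{lem:spread}. Used in Lemma~\ref{lem:epoch}.)
\end{lemma}
\begin{proof}
All phases except the last are ended by Rule~3, at a time not later than $t$. Call such a phase \emph{noisy} if some path of $\Yy$ pays more than $\delta$ during it, and \emph{quiet} otherwise. The paths of $\Yy$ pay at most $NR/2$ in total. So there are at most $NR/(2\delta)=2N^2R/r$ noisy phases.

Consider a phase on $[\tau,\tau']$ that is ended by Rule~3. Let $c$ be its center, $u$ its witness, and $c'$ the next center. The point $z_\tau$ lies in the convex set $\BB\cap E$, and taking the nearest point of this set does not increase the distance to $z_\tau$. Hence
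\[|c'-z_\tau|^2\leqslant|c-z_\tau|^2-2r\ip{u}{c-z_\tau}+r^2.\]
In any phase, the right side is at most $|c-z_\tau|^2+5rR$.

Now suppose that the phase is quiet. Since $u$ is a witness, every $y\in\Yy$ has $\ip{u}{y_\tau-c}<r$. By Lemma~\ref{lem:spread}, one of these paths has $\ip{u}{y_\tau-z_\tau}\geqslant3r$. So $\ip{u}{c-z_\tau}>2r$, and the right side is at most $|c-z_\tau|^2-3r^2$.

Replacing $z_\tau$ by $z_{\tau'}$ increases the squared distance to $c'$ by at most $4R|z_{\tau'}-z_\tau|$. The length of $z$ is at most $R/4$, so these increases add up to at most $R^2$. The initial squared distance is $|z_{s'}|^2\leqslant R^2$. Therefore the number $q$ of quiet phases satisfies
\[3r^2q\leqslant2R^2+5rR\cdot2N^2R/r\leqslant12N^2R^2.\]
The number of phases is at most $4N^2(R/r)^2+2N^2R/r+1\leqslant7N^2(R/r)^2$.
\end{proof}

\begin{lemma}\label{lem:epoch}
There is an absolute constant $A\geqslant1$ such that the phases of an epoch cost at most $104\,\sigma S_d$ in total, where
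\[S_d=\sum_{k=1}^dA^kC_{d-k}.\]
(Follows from Lemmas~\ref{lem:gap}, \ref{lem:phase} and~\ref{lem:count}. Used in the proof of Theorem~\ref{th:upper}.)
\end{lemma}
\begin{proof}
A stage of index $k$ that is ended by Rule~2 increases $\Phi_{k-1}$ by more than $\gamma_k/2$. By Lemma~\ref{lem:gap}, the total increase over the regular times of the epoch is less than $R/2$. So the epoch has at most $R/\gamma_k+1$ stages of index $k$. By Lemma~\ref{lem:count}, they contain at most
\[(R/\gamma_k+1)\cdot7N_k^2(R/r_k)^2=O\bigl(k^6\,10^{4k}\bigr)\]
phases. This is at most $A^k$ for a suitable absolute constant $A$. Now use Lemma~\ref{lem:phase} and $R=8\sigma$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{th:upper}.}
Consider an epoch that begins at time $s$ and is closed by request $t$. It has $\sigma\leqslant100(\Pi_t-\Pi_s)$. By Lemmas~\ref{lem:close} and~\ref{lem:epoch}, it costs at most
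\[(10400\,S_d+506)(\Pi_t-\Pi_s).\]
The increases of $\Pi$ add up to at most $3\,\Opt$. The last epoch is not closed, but it has $\sigma\leqslant2\,\Opt$ and so costs at most $208\,S_d\,\Opt$. Since $S_d\geqslant1$, the algorithm $\Alg_d$ is strictly competitive with ratio
\begin{equation}\label{eq:rec}
C_d=L\sum_{k=1}^dA^kC_{d-k},\qquad L=33000.
\end{equation}
Put $B=A(L+1)$. If $C_j\leqslant B^j$ for all $j<d$, then $C_d\leqslant LB^d\sum_{k\geqslant1}(L+1)^{-k}=B^d$.\hfill$\Box$

\section{Requests of low dimension}\label{sec:flat}

Say that a request has \emph{dimension at most $n$} if it is infinite outside some flat of dimension at most $n$. Different requests may have different flats.

\begin{theorem}\label{th:flat}
Admissible requests of dimension at most $n$ can be chased with strict competitive ratio $2^{O(n)}$ in Euclidean $\RR^d$, for every $d\geqslant n$.
\end{theorem}
\begin{proof}
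We use induction on $n$, for all $d$ at once. Let $C_n$ now denote the ratio for requests of dimension at most $n$. For $n=0$ all moves are forced, so $C_0=1$.

For $n\geqslant1$ we use the algorithm of Section~\ref{sec:upper} with two changes. First, if the first request of an epoch is regular, we serve it at a default point and begin the first stage only after it. This adds at most $3R$ to the cost of the epoch. Second, a phase of index $k$ runs the algorithm for requests of dimension at most $n-k$. Two points have to be checked.

\emph{The index can be chosen at most $n$.} Let $t>s$ be regular, and let $E$ be an $n$-dimensional subspace that contains all directions of the flat of $f_t$. By~\eqref{eq:step}, any $a,b\in\BB$ have points $a',b'$ in that flat with $V_t(a)\geqslant V_t(a')+|a-a'|$ and $V_t(b)\geqslant V_t(b')+|b-b'|$. Since $a'-b'\in E$, we have $|a-b|_E\leqslant|a-a'|+|b-b'|$. Hence $\Phi_n(t)\geqslant H^E(V_t)\geqslant0$. The proof of Lemma~\ref{lem:gap} now applies to the first $n$ differences.

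\emph{The dimension of the requests drops by $k$.} Let request $t$ be served by Rule~4 in a stage with subspace $E$. The points $y_t$ in~\eqref{eq:ball} have finite service cost, so they lie in the flat of $f_t$. By~\eqref{eq:ball}, this flat projects onto all of $E$. Its intersection with $c+E^\perp$ therefore has dimension at most $n-k$.

The other lemmas and their proofs are unchanged. We obtain~\eqref{eq:rec} with $n$ in place of $d$ and a larger constant $L$.
\end{proof}

\section{The lower bound}\label{sec:lower}

\begin{theorem}\label{th:lower}
In any normed space of dimension $d\geqslant1$, every deterministic algorithm for chasing quasiconvex functions has competitive ratio at least $2^d$. This holds even if all requests are penalty requests $(K,\pi)$ in which $K$ is a polytope.
\end{theorem}

The adversary keeps two offline solutions in parallel hyperplanes. One of them is idle, and the other plays the game of dimension $d-1$. The requests are cones with their apex at the idle solution. An online server between the hyperplanes is then, up to a central projection, also playing the smaller game. It pays in every such game, while the two offline solutions share the cost. The projection distorts distances, so we prove a statement that allows any discount $\eta$ on the online movement.

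\begin{lemma}\label{lem:adv}
Let $d\geqslant0$, $\mathcal{O}\in\RR^d$, $T>0$, $\eta>0$ and $0<\varepsilon\leqslant1$. There is an adversary that issues finitely many penalty requests $(K_t,\pi_t)$, choosing the $t$-th one on the basis of the server positions $x_0,\dots,x_{t-1}$. For every sequence of positions, with $x_0$ arbitrary, the following hold.
\begin{enumerate}
\item[(a)] The service cost of $x$ plus $\eta$ times its length is at least $T$.
\item[(b)] Some path from $\mathcal{O}$ has service cost at most $2^{-d}T$ and length at most $\varepsilon T$.
\item[(c)] Every $K_t$ is a polytope whose points are within distance $dT$ of $\mathcal{O}$. It is nonempty if $d\geqslant1$.
\end{enumerate}
(Used in the proof of Theorem~\ref{th:lower}.)
\end{lemma}
\begin{proof}
For $d=0$, issue the single request $(\emptyset,T)$. Let $d\geqslant1$, and assume that $\mathcal{O}=0$. Put
\[\ell=\varepsilon T/2,\qquad\Lambda=4(1+dT/\ell),\qquad T'=T/M,\]
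where $M$ is a positive integer with $T'\leqslant\eta\ell/4$. Let $Z_0$ and $Z_1$ be the hyperplanes on which the last coordinate is $0$ and $\ell$.

We maintain two offline paths, with current points $b_0\in Z_0$ and $b_1\in Z_1$. Initially $b_0=0$ and $b_1=(0,\dots,0,\ell)$, so the second path first travels a distance $\ell$. The sequence consists of $M$ blocks. In each block, the two paths will together travel at most $\varepsilon T'/2$. Hence we always have $|b_0|,|b_1|,|b_0-b_1|\leqslant\varepsilon T\leqslant T$.

\emph{One block.} Choose $i\in\{0,1\}$ such that the server is at distance at least $\ell/2$ from $Z_{1-i}$, and let $q=b_{1-i}$. Let $G$ be the closed ball of radius $(d-1)T'$ around $b_i$ in $Z_i$. The set
\[X=\{q+\theta(g-q):g\in G,\ 1/4\leqslant\theta\leqslant1\}\]
is compact and convex. Define $\Gamma:\RR^d\to G$ by $\Gamma(x)=g$, where $q+\theta(g-q)$ is the point of $X$ nearest to $x$.

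The map $\Gamma$ is $\Lambda$-Lipschitz. Taking the nearest point is 1-Lipschitz, so it is enough to consider two points $x=q+\theta(g-q)$ and $x'=q+\theta'(g'-q)$ of $X$. Their last coordinates give $|\theta-\theta'|\leqslant|x-x'|/\ell$. Further, $|g'-q|\leqslant dT$ and
\[\theta(g-g')=(x-x')-(\theta-\theta')(g'-q).\]
Since $\theta\geqslant1/4$, we get $|g-g'|\leqslant\Lambda|x-x'|$.

Now run the adversary for dimension $d-1$ in $Z_i$, with origin $b_i$ and parameters $T'$, $\eta/\Lambda$ and $\varepsilon/2$. Show it the positions $\Gamma(x)$, where $x$ is the position of the server. When it asks for $(K',\pi)$, issue
\[\bigl(\conv(K'\cup\{q\}),\ \pi\bigr).\]
Offline path $i$ follows the path given by (b) for this block. The other path stays at $q$ and pays nothing.

\emph{Proof of (a).} We show that each block contributes at least $T'$. If the server travels at least $\ell/4$ in the block, this follows from $\eta\ell/4\geqslant T'$. Otherwise it stays at distance at least $\ell/4$ from $Z_{1-i}$. Whenever its position $x$ lies in $\conv(K'\cup\{q\})$, we then have $x=q+\theta(g-q)$ with $g\in K'\subseteq G$ and $\theta\geqslant1/4$. So $\Gamma(x)=g\in K'$. Thus the service cost of $\Gamma(x)$ in the smaller game is at most that of $x$, and its length is at most $\Lambda$ times that of $x$. The claim follows from (a) for dimension $d-1$.

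\emph{Proof of (b) and (c).} The two offline paths have total service cost at most $M\cdot2^{-(d-1)}T'$. So one of them has service cost at most $2^{-d}T$. Each has length at most $\ell+M\varepsilon T'/2=\varepsilon T$. Every requested polytope contains $q$ and lies within distance $T+(d-1)T'\leqslant dT$ of $0$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{th:lower}.}
Choose $\alpha,\beta>0$ with $\alpha|x|\leqslant\|x\|\leqslant\beta|x|$, and apply Lemma~\ref{lem:adv} with $\eta=\alpha$. The algorithm pays at least $T$, while $\Opt\leqslant(2^{-d}+\beta\varepsilon)T$. Since $T$ can be arbitrarily large and $\varepsilon$ arbitrarily small, the ratio is at least $2^d$.\hfill$\Box$

\section{Notes and open problems}\label{sec:notes}

The requests enter the upper bound only through~\eqref{eq:hull}. Of the work function we used only that it is monotone, Lipschitz, and attained by paths. This supports the view in~\cite{Sitters} that a few extreme solutions and the shape of one request can be enough to prove competitiveness.

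The two bounds have the same source. To fix one coordinate of the online server, we need an offline solution on each side of it. A point between them may pay whenever either of them pays. For convex functions the two costs are averaged. For quasiconvex functions they are added, and this can happen once in every dimension.

\subsection{Open problems}

\begin{itemize}
\item[$\diamond$] Is the deterministic ratio $2^d\cdot\mathrm{poly}(d)$? For the related problem of chasing sets of $k$ points, the ratio is now known to be $\Theta(2^k)$~\cite{CT}.

\item[$\diamond$] Does randomization give a polynomial ratio against an oblivious adversary? The adversary of Lemma~\ref{lem:adv} watches the server. For sets of $k$ points, randomization reduces the ratio to $O(k^2)$~\cite{BCR}.

\item[$\diamond$] Is the ratio polynomial for penalty requests whose sets are half-spaces? Our lower bound uses polytopes of lower dimension.

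\item[$\diamond$] Does Theorem~\ref{th:flat} hold in every normed space, with a ratio that does not depend on $d$? Our proof uses orthogonal projections.
\end{itemize}

\end{document}
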